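\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{cite}
\usepackage{array}
\usepackage[font=small,labelfont=bf]{caption}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\DontPrintSemicolon

\newcommand{\defn}[1]{\textbf{\emph{#1}}}
\newcommand{\card}[1]{\left|#1\right|}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\start}{\mathsf{start}}
\newcommand{\accept}{\mathsf{accept}}
\newcommand{\eps}{\epsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\title{A Cube-Root Barrier for Nearly Work-Efficient\\ Shortcutting of Digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  The standard way to solve digraph reachability in parallel is to
  lower the diameter by adding shortcuts and then to run a
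  breadth-first search.  On sparse graphs with $n$ vertices, this
  approach attains span $n^{1/2+o(1)}$ with nearly linear work.  The
  known limits on the approach are much lower, and in its most general
  form, where new (Steiner) vertices may be added, the limit is only
  $n^{1/56}$.

  This paper proves a conditional limit of $n^{1/3}$.  Reducing the
  diameter of a sparse DAG to $n^{1/3-\eps}$ takes time
  $n^{1+\Omega(\eps)}$, even sequentially and even with Steiner
  vertices, and reducing it to $n^{\beta}$ takes time
  $n^{2-O(\sqrt\beta)}$.  For subpolynomial diameter, computing the
  whole transitive closure is therefore essentially optimal.  If exact
  distances must be preserved, the limit rises to $n^{1/2}$, already
  in unweighted undirected graphs.  The assumption is that
  nondeterministic algorithms cannot recognize tautological branching
  programs exponentially faster than by exhaustive search.  For
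  shortcuts without Steiner vertices, the same assumption about
  randomized algorithms also suffices.

  The proofs measure the cost of discovering shortcuts rather than
  their number.  A shortcut attests to every arc that it skips, and the
  graphs constructed here have long paths that jointly run a program on
  more inputs than there are arcs.  The main construction achieves this
  with only three long coordinates.
\end{abstract}

\section{Introduction}\label{sec:intro}

Adding shortcuts and then searching is the one established route to
efficient parallel reachability in sparse digraphs.  This paper gives
evidence that the route cannot go below span $n^{1/3}$.

The \defn{work} of a parallel algorithm counts its operations, and its
\defn{span} is its running time on unboundedly many processors.  On a
graph with $n$ vertices and $m$ arcs, parallel breadth-first search
(BFS) finds the vertices reachable from a source with linear work.  It
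uses one round per layer, so in the worst case its span is at least the
\defn{diameter}, meaning the largest finite distance.  A
\defn{shortcut} is a new arc whose tail could already reach its head.
The shortcutting approach first adds shortcuts until the diameter is
small and then runs BFS.  For the whole to be nearly work efficient,
the first phase must take $(n+m)^{1+o(1)}$ work.

\paragraph{Remark.} All bounds in this paper are on the
\emph{sequential} time of the first phase.  They apply to the work of a
parallel algorithm in any of the usual models, and no background in
parallel algorithms is needed to read the proofs.

\paragraph{Problem and history.}
How small a diameter can be obtained in almost linear time?  Sampling,
as in Ullman and Yannakakis~\cite{UY91}, gives diameter
$\tilde O(\sqrt n)$ but needs about $\sqrt n$ graph searches.
Fineman~\cite{Fineman18} gave the first nearly linear-time construction
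with a polynomial saving, reaching $\tilde O(n^{2/3})$, and he asked
for lower bounds on the tradeoff between work and span.  Jambulapati,
Liu, and Sidford~\cite{JLS19} reached $n^{1/2+o(1)}$, and Ashvinkumar
et al.~\cite{ABPS26} went below $\sqrt n$ on graphs that are not
sparse.  Kogan and Parter showed that $\tilde O(n)$ shortcuts always
suffice for diameter $\tilde O(n^{1/3})$~\cite{KP22}, but their
construction takes $\tilde O(mn^{1/3})$ time~\cite{KP23}.

Most lower bounds say that good shortcuts do not \emph{exist}.
Hesse~\cite{Hesse03} proved the first of these, and later
work~\cite{HP21,LWWX22,HXX25} raised the diameter forced by $O(m)$
shortcuts to $n^{2/9}$.  BFS is equally happy, however, with any graph
that has the right reachability relation on the original vertices.
Adding Steiner vertices defeats all of those
constructions~\cite{Reviving}, and the first polynomial bound that
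withstands them is the recent $n^{1/56}$ of Bernstein et
al.~\cite{BFHHS26}.  That paper asks whether Steiner vertices allow a
diameter below $n^{1/3}$, with algorithmic applications in mind.

Haeupler, Roeyskoe, and Zhang~\cite{HRZ26} bring in the cost of
construction.  They require each shortcut to be \defn{certified}, i.e.,
to be the concatenation of two other arcs, and they prove a bound of
$\tilde\Omega(n^{1/4})$ for $\tilde O(m)$ certified shortcuts.  They
describe $n^{1/4}$ as a barrier for current techniques, because making
the hard graph sparse costs an extra dimension.
Table~\ref{table:comparison} collects these results.

\begin{table}[t]
  \centering\small
  \setlength\extrarowheight{2pt}
  \begin{tabular}{|l|c|c|c|c|}\hline
    & Reachability & Exact distances & Steiner vertices? & Condition\\ \hline\hline
    Hesse~\cite{Hesse03} & $1/17$ & & No & none\\ \hline
    Hoppenworth et al.~\cite{HXX25} & $2/9$ & $2/7$ & No & none\\ \hline
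    Haeupler et al.~\cite{HRZ26} & $1/4$ & $1/3$ & No & certified output\\ \hline
    Bernstein et al.~\cite{BFHHS26} & $1/56$ & $1/56$ & Yes & none\\ \hline
    This paper & $1/3$ & & No & Hypothesis~\ref{hyp:rand}\\ \hline
    This paper & $1/3$ & $1/2$ & Yes & Hypothesis~\ref{hyp:nondet}\\ \hline
  \end{tabular}
  \caption{Limits on efficient diameter reduction.  Each entry is the
    exponent of $n$ in the lower bound.  The distance column is for
    unweighted graphs.  The first four rows limit the number of added
    arcs, and the last two limit the construction time.}
  \label{table:comparison}
\end{table}

\subsection{Hypotheses and Contributions}

The hardness comes from branching programs, which include CNFs and
Boolean formulas as special cases.  A program on $\lambda$ variables is
a \defn{tautology} if it accepts all $2^\lambda$ inputs.  Its size
$S\geq\lambda$ is its number of nodes.

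\begin{hypothesis}\label{hyp:rand}
  For no constant $\gamma>0$ does a bounded-error randomized algorithm
  recognize tautological branching programs in time
  $2^{(1-\gamma)\lambda}S^{O(1)}$.
\end{hypothesis}

\begin{hypothesis}\label{hyp:nondet}
  For no constant $\gamma>0$ does a nondeterministic algorithm
  recognize tautological branching programs in time
  $2^{(1-\gamma)\lambda}S^{O(1)}$.
\end{hypothesis}

Assumptions of the first kind were introduced by Abboud, Hansen,
Vassilevska Williams, and Williams~\cite{AHVW16}, and nondeterministic
versions of such assumptions by Carmosino et al.~\cite{CGIMPS16}.  The
choice of branching programs matters.  The exponential time hypothesis
for $k$-CNFs has recently been refuted~\cite{ETH26}, as has the
hyperclique hypothesis~\cite{Fischer26}.  The new running time for $M$
clauses of width $k$ is $2^{O(kM/\sqrt{\log M})}$~\cite{SharpETH26},
which gives no saving once the input has length, say, $\lambda^2$.  The
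hypotheses above allow programs of any polynomial or subexponential
size, and I know of no algorithm that contradicts either one.  A
deterministic algorithm that did would show, by Williams's
connection between satisfiability and circuit lower
bounds~\cite{Williams14}, that $\mathsf{NEXP}$ does not have
polynomial-size formulas.

A \defn{Steiner shortcutting} of $G=(V,E)$ with diameter $\Delta$ is a
digraph $H$ on a superset of $V$ such that, for $x,x'\in V$, (i) if $x$
reaches $x'$ in $H$ then it does so in $G$, and (ii) if $x$ reaches
$x'$ in $G$ then it does so within $\Delta$ arcs in $H$.  A
construction algorithm is \defn{safe} if every output satisfies~(i).  A
safe algorithm is only required to meet~(ii) and its time bound with
\emph{positive} probability.  Deterministic and Las Vegas algorithms
are safe.  So are Monte Carlo algorithms that add an arc only after
finding a path, such as those of~\cite{Fineman18,JLS19}.

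\begin{theorem}\label{thm:main}
  Let $\beta$ and $\tau$ be constants such that either
  \begin{enumerate}
  \item[(a)] $\beta=1/3-\eps$ for some $0<\eps\leq1/4$, and
    $\tau<1+\eps/5$, or
  \item[(b)] $0<\beta<1/25$ and $\tau\leq 2-5\sqrt\beta$.
  \end{enumerate}
  Consider the task of reducing the diameter of every DAG with $n$
  vertices and $O(n)$ arcs to $O(n^\beta)$ in time $O(n^\tau)$.
  \begin{enumerate}
  \item Under Hypothesis~\ref{hyp:nondet}, no safe algorithm does so,
    even if it may output any Steiner shortcutting.
  \item Under Hypothesis~\ref{hyp:rand}, no randomized algorithm does
    so with probability $2/3$ by adding ordinary shortcuts.
  \end{enumerate}
\end{theorem}

The contributions, and the places where they are proved, are as follows.
\begin{itemize}
\item (Sections~\ref{sec:reduction} and~\ref{sec:cube}.)  The
  cube-root barrier, case~(a).  The best span of nearly work-efficient
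  shortcutting lies between $n^{1/3-o(1)}$ and $n^{1/2+o(1)}$.  A
  polynomial improvement on the Kogan--Parter diameter, with or without
  Steiner vertices, cannot be constructed in almost linear time.  The
  bound extends to every data structure that lets reachability be
  verified quickly.
\item (Section~\ref{sec:ordinary}.)  A reduction for ordinary shortcuts
  that needs neither nondeterminism nor safety.
\item (Section~\ref{sec:small}.)  The quadratic bound, case~(b).  The
  transitive closure of a sparse graph takes $O(n^2)$ time, so for
  diameter $n^{o(1)}$ the exponent $2$ is tight.
\item (Section~\ref{sec:distance}.)  A square-root barrier for
  preserving exact distances in unweighted undirected graphs.  The
  exponent $1/2$ is the one attained by sampling.  Without a time
  limit, sampling is known to be optimal for $O(n)$ added edges in
  \emph{weighted} graphs without Steiner vertices~\cite{BH23}.
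\end{itemize}

\paragraph{What is not proved.}  The results are conditional, and they
fall short of a lower bound for all parallel reachability algorithms.
They concern algorithms whose first phase serves all sources at once.
Some such restriction is needed in a bound on sequential time, since
one search suffices to join a known source to everything it reaches.
The gap between $1/3$ and $1/2$ also remains.

\subsection{Reduction and Analysis Overview}

Start from a familiar graph.  It has $Q$ layers of arcs, each layer of
vertices is a box in $\Z^2$, and an arc with \defn{label}
$u\in\{0,\dots,N-1\}$ adds $(u,u^2)$ to the position.  By convexity, a
path that uses the same label $v$ throughout is the only path between
its endpoints.  Call it a \defn{line} with \defn{direction} $v$.  For
small $N$ the graph has about $Q^3$ vertices.

Let each pair of a vertex and a direction name one input of a branching
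program, and keep the corresponding arc only if the program accepts
that input.  The program is then a tautology exactly when the ends of
every line are still connected.  There are $Q$ times fewer lines than
inputs.  If the diameter can be cut to $\Delta\ll Q$, then one short
path per line is a proof of tautology that is $Q/\Delta$ times shorter
than the truth table.

As it stands this argument saves nothing, because the graph has one arc
per input and building it is already an exhaustive search.  The
remedy is to make each step of a line out of arcs that many directions
share.  Split $v$ into two digits, let each arc reveal only one digit,
and carry the state of the program in the vertex.  The degree falls to
$\sqrt N$.  But now the two digits need separate coordinates to keep
them consistent along the path.  Both coordinates grow in proportion to
$Q$, so the graph has $Q^4$ vertices.  This is the extra dimension
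noted in~\cite{HRZ26}.

\paragraph{Removing the extra dimension.}
The key step is to use both kinds of arcs, at different frequencies.
The frequent arcs reveal single digits and record them in \emph{short}
registers.  Before these registers can grow large, a rare arc reveals
all of $v$, subtracts the amount by which the short registers should
have grown, and records $v$ in one \emph{long} register.  The rare arcs
have degree $N$, but there are few enough of them not to dominate.
Convexity in the long register forces all rare arcs to be right, and
only then does convexity in the short registers force the frequent
ones.  The sizes of the short registers do not depend on $Q$.  The only
long coordinates are the layer and the two coordinates of the long
register, which gives the exponent $1/3$.

\paragraph{Origins of the ideas.}
Unique paths from convexity go back to Behrend~\cite{Behrend46} and
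Hesse~\cite{Hesse03}, and splitting a direction into parts is the
alternation product of~\cite{Hesse03,HP21,LWWX22}.  Haeupler et
al.~\cite{HRZ26} observed that a certified shortcut must pay for the
length of the path it skips; the reduction here extracts that payment
from an arbitrary algorithm.  The closest earlier reduction is that of
Tierno and Yang~\cite{TY26}.  They encode candidate hypercliques as
directions of lattice paths, in order to show that \emph{estimating} the
diameter is hard.  Nondeterministic hypotheses have been used to rule
out other compact objects, for example by Chukhin et al.~\cite{CKMS24}.

\section{Preliminaries}\label{sec:prelim}

This section fixes notation and records the one fact about convexity
that is needed.

Write $[k]=\{0,1,\dots,k-1\}$ and $\lg=\log_2$.  A \defn{box} is a set
$[k_1]\times\dots\times[k_c]$, and reducing a vector of $\Z^c$
\defn{modulo} this box means reducing coordinate $i$ modulo $k_i$.
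Algorithms run on a RAM whose word size is logarithmic in the size of
the graph at hand.

A \defn{branching program} is a DAG with a node $\start$ and two sinks,
$\accept$ and $\mathsf{reject}$.  Every other node names a variable and
has one successor for each value of that variable.  On a given input,
the program walks from $\start$ to a sink, taking fewer than $S$ steps.
The words \emph{node} and \emph{vertex} are reserved for programs and
for the graphs being shortcut, respectively.

\paragraph{Witness schemes.}
The proof of the first part of Theorem~\ref{thm:main} uses very little
about shortcuts.  The following notion is a time-bounded version of
certificates in data structures~\cite{WY14}.

\begin{definition}
  A \defn{witness scheme} with preprocessing time $P$ and witness time
  $\Delta$ is a pair of nondeterministic algorithms.  The first reads a
  graph $G$ and writes a data structure.  The second, the
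  \defn{verifier}, receives two vertices $x,x'$ and may read both $G$
  and the data structure.  Two conditions are required.
  \begin{enumerate}
  \item After any run of the first algorithm, the verifier can accept
    $(x,x')$ only if $x$ reaches $x'$.
  \item Some run of the first algorithm takes time at most $P$ and lets
    the verifier accept every reachable pair in time at most $\Delta$.
  \end{enumerate}
\end{definition}

A safe algorithm for Steiner shortcuttings with time $P$ and diameter
$\Delta$ gives a witness scheme with times $O(P)$ and $O(\Delta)$.  The
first algorithm guesses the coin tosses and writes the list of arcs of
$H$.  The verifier guesses at most $\Delta$ entries of the list and
checks that they form a path from $x$ to $x'$.

\paragraph{Tools.}
For an integer $u$, let $g(u)=(u,u^2)$.

\begin{lemma}\label{lem:convex}
  If $g(u_1)+\dots+g(u_k)=k\,g(v)$, then $u_1=\dots=u_k=v$.
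\end{lemma}
\begin{proof}
  We have $\sum_i(u_i-v)^2=kv^2-2v\cdot kv+kv^2=0$.
\end{proof}

\section{From Short Witnesses to Fast Tautology Testing}\label{sec:reduction}

This section reduces the lower bound to the construction of a
geometric object called a scanner.  A pair $(\beta^*,\tau^*)$ will be
called \emph{scannable} if, roughly, there are graphs of size $n$ whose
lines have length $n^{\beta^*}$ and together test $n^{\tau^*}$ inputs.
The exact meaning is in Definition~\ref{def:scannable}.

\begin{theorem}\label{thm:witness}
  Let $(\beta^*,\tau^*)$ be scannable, and let $\beta<\beta^*$ and
  $\tau<\tau^*$.  If DAGs with $n$ vertices and at most $n$ arcs have a
  witness scheme with preprocessing time $O(n^\tau)$ and witness time
  $O(n^\beta)$, then Hypothesis~\ref{hyp:nondet} is false.
\end{theorem}

\subsection{Scanners}

A scanner depends on the number of variables $\lambda$ and on the size
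$S$, but not otherwise on the program.  It is made of the following
data.
\begin{itemize}
\item Boxes $C\subseteq B\subseteq\Z^c$, where $c$ is a constant.  The
  elements of $B$ are \defn{positions}.
\item \defn{Stages} $t=1,\dots,L$.  Stage $t$ has a set $U_t$ of
  labels, and label $u$ has a \defn{displacement}
  $\delta_t(u)\in\Z^c$.  The stages are divided into $Q$ intervals of
  at least two stages each, called \defn{rounds} and indexed by $[Q]$.
\item A set of $N$ directions.  Direction $v$ selects a label
  $u_t(v)\in U_t$ at each stage.
\end{itemize}
Let $\sigma_t(v)=\sum_{t'\leq t}\delta_{t'}(u_{t'}(v))$.  A line is a
pair $(p,v)$ with $p\in C$, and its position after stage $t$ is
$p_t=p+\sigma_t(v)$.  Finally, each line $(p,v)$ and round $j$ are
given an input $\alpha(p,v,j)\in\{0,1\}^\lambda$.

\begin{definition}\label{def:scanner}
  These data form a \defn{scanner} if the following hold.
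  \begin{enumerate}
  \item (Containment.)  All positions of all lines are in $B$.
  \item (Coverage.)  The map $\alpha$ is a bijection onto
    $\{0,1\}^\lambda$.  In particular there are $2^\lambda/Q$ lines.
  \item (Legibility.)  Each stage $t$ has a set $X_t$ of variables and
    a function $\mathit{read}_t(q,u)$ that assigns values to them, given
    a position and a label.  If $t$ is in round $j$, then for every line
    $(p,v)$ the values $\mathit{read}_t(p_{t-1},u_t(v))$ agree with
    $\alpha(p,v,j)$.  Every round contains $S$ disjoint intervals,
    called \defn{passes}, in each of which the sets $X_t$ cover all
    variables.
  \end{enumerate}
  The scanner is \defn{rigid} if the labels selected in any one round
  determine the direction, and if for every direction $v$ the only
  label sequence $u_1,\dots,u_L$ with
  $\sum_t\delta_t(u_t)=\sigma_L(v)$ is the one selected by~$v$.
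\end{definition}

\begin{definition}\label{def:scannable}
  Let $\beta^*>0$ and $\tau^*>1$.  The pair $(\beta^*,\tau^*)$ is
  \defn{scannable} if for all $1\leq\lambda_0\leq S$ there is a rigid
  scanner with $\lambda_0\leq\lambda\leq\lambda_0+O(1)$ such that, for
  $n_0=2^{\lambda_0/\tau^*}$,
  \[
    Q=\Theta\big(n_0^{\beta^*}\big),\qquad
    \card{B}\sum_t\card{U_t}\leq n_0S^{O(1)},\qquad
    L^2N\leq n_0S^{O(1)} ,
  \]
  and such that all of its parameters and maps can be evaluated in time
  $S^{O(1)}$.
\end{definition}

Here and below $S\geq2$, so $S^{O(1)}$ absorbs constants as well as
powers of $\lambda$.  The scanners in this paper are given by explicit
formulas, so the last requirement is immediate for them.

\subsection{The Program Graph}

Fix a scanner and a program of size $S$.  The \defn{program graph} $G$
has a vertex $(t,q,s)$ for each $0\leq t\leq L$, each position $q$, and
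each node $s$, with one exception: if $t=0$ or $t$ is the last stage of
a round, then only $s=\start$ is present.

For each vertex $(t-1,q,s)$ and each label $u\in U_t$ with
$q'=q+\delta_t(u)\in B$, define a node $s'$ as follows.  If $s$ names a
variable in $X_t$, then $s'$ is the successor of $s$ for the value
given by $\mathit{read}_t(q,u)$.  Otherwise $s'=s$.
\begin{itemize}
\item If $t$ is not the last stage of a round, add an arc with label
  $u$ to $(t,q',s')$.
\item If $t$ is the last stage of a round, add an arc with label $u$ to
  $(t,q',\start)$ when $s'=\accept$, and add no arc otherwise.
\end{itemize}
The graph is a layered DAG with $O(S\card{B}\sum_t\card{U_t})$ vertices
and arcs, and it can be written down in $S^{O(1)}$ time per
vertex--label pair.  Building it never requires running the program to
the end on any input.

\begin{lemma}\label{lem:simulate}
  Consider a line $(p,v)$, and let round $j$ consist of stages
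  $a+1,\dots,b$.  The graph $G$ has a path from $(a,p_a,\start)$ with
  labels $u_{a+1}(v),\dots,u_b(v)$ if and only if the program accepts
  $\alpha(p,v,j)$.  Such a path ends at $(b,p_b,\start)$.
\end{lemma}
\begin{proof}
  Follow the labels.  The positions met are those of the line, so they
  lie in $B$, and only the last arc can be missing.  By legibility,
  each change of node is a step of the program on input
  $\alpha(p,v,j)$.  If a pass begins at a node that is not a sink, then
  the variable of that node lies in $X_t$ for some stage $t$ of the
  pass, so the program takes a step during the pass.  After $S$ passes
  it has reached its sink.  The last arc is present exactly when that
  sink is $\accept$.
\end{proof}

A path with other labels may feed the program inconsistent values.
Rigidity ensures that no such path joins two points of a line.

\begin{lemma}\label{lem:attest}
  Let the scanner be rigid, let $(p,v)$ be a line, and let $a<b$.  Every
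  path in $G$ from a vertex $(a,p_a,s)$ to a vertex $(b,p_b,s')$ uses
  the labels selected by $v$.  If there is such a path, then the
  program accepts $\alpha(p,v,j)$ for every round $j$ contained in
  stages $a+1,\dots,b$.
\end{lemma}
\begin{proof}
  Extend the labels of the path to all stages, using $u_t(v)$ for
  $t\leq a$ and for $t>b$.  The total displacement is $\sigma_L(v)$, so
  rigidity gives the first claim.  A round contained in stages
  $a+1,\dots,b$ begins in a layer where only the node $\start$ is
  present.  Lemma~\ref{lem:simulate} therefore applies to it.
\end{proof}

The \defn{ends} of the line $(p,v)$ are the vertices $(0,p,\start)$ and
$(L,p_L,\start)$.

\begin{lemma}\label{lem:taut}
  For a rigid scanner, the program is a tautology if and only if the
  first end of every line reaches its second end.
\end{lemma}
\begin{proof}
  If the program is a tautology, concatenate the paths given by
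  Lemma~\ref{lem:simulate}.  For the converse, apply
  Lemma~\ref{lem:attest} with $a=0$ and $b=L$, and use coverage.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:witness}}

Given a program with $\lambda_0$ variables and size $S$, take the
scanner from Definition~\ref{def:scannable}, treating the $O(1)$ extra
variables as unused.  Build $G$ and add isolated vertices until the
number of arcs is at most the number of vertices $n$.  Then
$n\leq n_0S^{O(1)}$.

Run the preprocessing algorithm, and then run the verifier on the ends
of each line.  Reject if any of these runs exceeds its time bound, and
accept if every run of the verifier accepts.  By Lemma~\ref{lem:taut}
and the two conditions on a witness scheme, there is an accepting
computation exactly when the program is a tautology.

There are $2^\lambda/Q$ lines, so the running time is
\begin{equation}\label{eq:time}
  S^{O(1)}\left(n_0^{\max\{\tau,1\}}+2^{\lambda_0}\,n_0^{\beta-\beta^*}\right)
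  \leq 2^{(1-\gamma)\lambda_0}S^{O(1)},
\end{equation}
where
$\gamma=\min\{\tau^*-\max\{\tau,1\},\ \beta^*-\beta\}/\tau^*>0$. \qed

\section{A Scanner with Three Long Coordinates}\label{sec:cube}

This section gives the main construction.

\begin{theorem}\label{thm:cube}
  For $1/12\leq\beta^*<1/3$, the pair
  $\big(\beta^*,\ 1+(1-3\beta^*)/15\big)$ is scannable.
\end{theorem}

\subsection{The Construction}\label{sec:construction}

The parameters are powers of two $r$, $\ell$, and $T$.  This section
eventually sets $\ell=r$; Section~\ref{sec:distance} uses a different
value.

There are $N=r^2$ directions $v\in[r^2]$.  The \defn{digits} of a
number $u\in[r^2]$ are the numbers $u^{(1)},u^{(2)}\in[r]$ with
$u=u^{(1)}+ru^{(2)}$.  A position consists of three \defn{registers}
$q^0,q^1,q^2\in\Z^2$.  Register $0$ is long, and registers $1$ and $2$
are short.  There are two kinds of stages.
\begin{itemize}
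\item A \defn{probe of digit $i$}, for $i\in\{1,2\}$, has labels
  $u\in[r]$.  Label $u$ adds $g(u)$ to register $i$.  Direction $v$
  selects $v^{(i)}$.
\item A \defn{reset} has labels $u\in[r^2]$.  Label $u$ adds $g(u)$ to
  register $0$, and for $i=1,2$ it subtracts $\ell S\,g(u^{(i)})$ from
  register $i$.  Direction $v$ selects $v$.
\end{itemize}
A pass is a probe of digit $1$ followed by a probe of digit $2$, and a
round is $S$ passes.  The rounds are grouped into $T$ \defn{epochs} of
$\ell$ rounds each, so $Q=T\ell$.  One reset is appended to the last
round of each epoch.  The boxes are
\begin{align*}
  C&=\big([Tr^2]\times[Tr^4]\big)\times\big([\ell r]\times[\ell r^2]\big)^2,\\
  B&=\big([2Tr^2]\times[2Tr^4]\big)\times\big([2S\ell r]\times[2S\ell r^2]\big)^2.
\end{align*}
Let $q$ be the position of the line $(p,v)$ at the beginning of round
$j$.  The input $\alpha(p,v,j)$ is the concatenation of the binary
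representations of $j$, of $v$, and of $q$ reduced modulo $C$.  All
ranges are powers of two, and $2^\lambda=Qr^2\card{C}$.

\subsection{Correctness}

\begin{lemma}\label{lem:isscanner}
  The construction is a scanner.
\end{lemma}
\begin{proof}
  (Containment.)  Along a line, register $0$ equals its initial value
  plus $k\,g(v)$, where $k\leq T$ is the number of resets so far.  An
  epoch has $\ell S$ probes of each digit, so each reset returns both
  short registers to their initial values.  Register $i$ therefore
  equals its initial value plus $k'g(v^{(i)})$ for some
  $0\leq k'\leq\ell S$.  All of these values are in $B$.

  (Coverage.)  Fix $j$ and $v$.  Then $q$ is $p$ plus a fixed vector, so
  the map that sends $p$ to $q$ modulo $C$ is a permutation of $C$.

  (Legibility.)  Let $t$ be the probe of digit $i$ in pass $h\in[S]$ of
  round $j$.  Let $X_t$ consist of the bits that represent $j$,
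  $v^{(i)}$, $q^0$, and $q^i$.  The stage determines $j$, and the label
  $u$ on the line equals $v^{(i)}$.  Register $0$ has not changed since
  the round began, so it holds $q^0$.  Register $i$ holds
  $q^i+h\,g(u)$, from which $q^i$ is obtained by subtraction.  These
  formulas, reduced modulo $C$, define $\mathit{read}_t$ for all
  positions and labels.  The two probes of a pass cover all variables.
  For a reset, let $X_t$ be empty.
\end{proof}

\begin{lemma}\label{lem:rigid}
  The scanner is rigid.
\end{lemma}
\begin{proof}
  Each round probes both digits, so its labels determine $v$.  Now
  consider any label sequence with total displacement $\sigma_L(v)$.
  This displacement is $T\,g(v)$ in register $0$ and zero in registers
  $1$ and~$2$.

  Only the $T$ resets change register $0$.  By Lemma~\ref{lem:convex},
  all of them have label $v$.

  It follows that the resets subtract exactly $T\ell S\,g(v^{(i)})$ from
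  register $i$.  The $T\ell S$ probes of digit $i$ must add the same
  amount.  By Lemma~\ref{lem:convex} again, all of them have label
  $v^{(i)}$.
\end{proof}

\subsection{Size and Choice of Parameters}

\paragraph{Proof of Theorem~\ref{thm:cube}.}
Set $\ell=r$, so that $Q=Tr$.  Then
\[
  \card{C}=T^2r^6\cdot(\ell^2r^3)^2=Q^2r^{14},\qquad
  \card{B}=64S^4\card{C},\qquad
  2^\lambda=Q^3r^{16}.
\]
An epoch has $2S\ell$ probes with $r$ labels each and one reset with
$r^2$ labels.  The choice $\ell=r$ makes the reset no more expensive
than the probes, and $\sum_t\card{U_t}\leq3SQr$.  Hence
\[
  \card{B}\sum_t\card{U_t}\leq192\,S^5\,Q^3r^{15},\qquad
  L^2N\leq 9S^2Q^2r^2 .
\]
Up to powers of $S$, there are thus $r$ times more inputs than arcs.

Let $\rho=(1-3\beta^*)/15$ and $\tau^*=1+\rho$, and note that
$0<\rho<\beta^*$.  With $n_0=2^{\lambda_0/\tau^*}$, obtain $r$ and $T$
by rounding $n_0^{\rho}$ and $n_0^{\beta^*-\rho}$ up to powers of two.
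Then $Q=\Theta(n_0^{\beta^*})$ and $Q^3r^{15}=\Theta(n_0)$.  Also
$2^\lambda=Q^3r^{16}$ is at least $n_0^{1+\rho}=2^{\lambda_0}$ and at
most a constant times that.  Together with
Lemmas~\ref{lem:isscanner} and~\ref{lem:rigid}, this verifies
Definition~\ref{def:scannable}. \qed

\paragraph{Proof of Theorem~\ref{thm:main}, part 1, case (a).}
For $\beta=1/3-\eps$ we have $\beta\geq1/12$ and
$(1-3\beta)/15=\eps/5$.  Choose $\beta^*\in(\beta,1/3)$ so close to
$\beta$ that $\tau<1+(1-3\beta^*)/15$.  Apply
Theorems~\ref{thm:cube} and~\ref{thm:witness}. \qed

\medskip
The scanner has $Q^2r^{16}$ lines, which is $\Theta(n_0/T)$ and hence
far fewer than the size of the graph.  One shortcut per line would
serve every pair that the proof uses.  The obstacle is entirely the
time needed to learn that those shortcuts are valid.

\section{Ordinary Shortcuts without Nondeterminism}\label{sec:ordinary}

The reduction above guesses a short path for each line.  This section
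shows that when there are no Steiner vertices, guessing is unnecessary.
Searching for the paths would be too slow.  Instead, each long shortcut
is assigned to the one line that can use it.

\begin{theorem}\label{thm:ordinary}
  Let $(\beta^*,\tau^*)$ be scannable, and let $\beta<\beta^*$ and
  $\tau<\tau^*$.  Suppose that a randomized algorithm, given a DAG with
  $n$ vertices and at most $n$ arcs, runs in time $O(n^\tau)$ and with
  probability at least $2/3$ outputs shortcuts that reduce the diameter
  to at most $\Delta=O(n^\beta)$.  Then Hypothesis~\ref{hyp:rand} is
  false.
\end{theorem}

\begin{algorithm}[t]
  \small
  \caption{Testing a tautology with ordinary shortcuts}\label{alg:check}
  build the program graph $G$, padded with isolated vertices\;
  run the shortcutting algorithm on $G$, obtaining a list $F$ of arcs\;
  \ForEach{direction $v$ and $0\leq a<b\leq L$ such that stages $a+1,\dots,b$ contain a round}{
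    store $v$ in a dictionary under the key $(a,b,\sigma_b(v)-\sigma_a(v))$\;
  }
  \ForEach{arc of $F$ from a vertex $(a,q,s)$ to a vertex $(b,q',s')$}{
    \If{the key $(a,b,q'-q)$ holds a direction $v$, and $p=q-\sigma_a(v)$ is in $C$}{
      record on line $(p,v)$ the interval of rounds contained in stages $a+1,\dots,b$\;
    }
  }
  \ForEach{line $(p,v)$}{
    let $J$ be the set of rounds outside all of its recorded intervals\;
    \lIf{$\card{J}>\Delta$}{\KwRet ``not a tautology''}
    \lIf{the program rejects $\alpha(p,v,j)$ for some $j\in J$}{\KwRet ``not a tautology''}
  }
  \KwRet ``tautology''\;
\end{algorithm}

The reduction is Algorithm~\ref{alg:check}.  The first lemma shows that
its dictionary is well defined.

\begin{lemma}\label{lem:keys}
  No two directions are stored under the same key.
\end{lemma}
\begin{proof}
  Suppose $v$ and $v'$ have the same displacement over stages
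  $a+1,\dots,b$.  Take the labels of $v$ and replace them on those
  stages by the labels of $v'$.  The total displacement is still
  $\sigma_L(v)$, so by rigidity nothing has changed.  The stages contain
  a round, and its labels determine the direction.  Thus $v=v'$.
\end{proof}

\begin{lemma}\label{lem:check}
  If $F$ consists of shortcuts and reduces the diameter to at most
  $\Delta$, then Algorithm~\ref{alg:check} answers correctly.
\end{lemma}
\begin{proof}
  Suppose the answer is ``tautology.''  An interval recorded on a line
  comes from a shortcut between positions $p_a$ and $p_b$ of that line,
  so $G$ has a path between its endpoints.  By Lemma~\ref{lem:attest},
  the program accepts the inputs of all rounds in the interval.  The
  inputs of the other rounds were tested directly.  By coverage, every
  input is accepted.

  Conversely, suppose that the program is a tautology.  It suffices to
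  show that $\card{J}\leq\Delta$ for each line.  By
  Lemma~\ref{lem:taut}, its ends are joined in $G\cup F$ by a path $\pi$
  of at most $\Delta$ arcs.  Expanding the shortcuts gives a path in
  $G$, which follows the positions of the line by
  Lemma~\ref{lem:attest}.  So all vertices of $\pi$ lie at positions of
  the line.

  Consider a round.  If a single arc of $\pi$ spans it, then that arc is
  in $F$, since a round has at least two stages.  By
  Lemma~\ref{lem:keys}, the arc is assigned to this line, and the round
  is not in $J$.  Otherwise an internal vertex of $\pi$ lies in a layer
  strictly inside the round.  There are fewer than $\Delta$ such
  vertices, and each is strictly inside at most one round.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:ordinary}.}
By Lemma~\ref{lem:check}, the answer is correct with probability at
least $2/3$.  It remains to bound the time.  The dictionary has at most
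$L^2N\leq n_0S^{O(1)}$ entries and can be kept as a sorted array.  Each
of the $O(n^\tau)$ arcs of $F$ yields at most one interval, stored by
its endpoints.  After sorting the intervals, each set $J$ is obtained
as a list of gaps, in time linear in the number of intervals on its
line plus one.  The program is then run at most $\Delta$ times per
line.  The total is again bounded by~\eqref{eq:time}. \qed

\medskip
Part~2 of Theorem~\ref{thm:main} in case~(a) follows, with the same
choice of $\beta^*$ as in Section~\ref{sec:cube}.

\section{Smaller Diameters}\label{sec:small}

This section proves case~(b) of Theorem~\ref{thm:main}.  When $Q$ is a
small power of $n$, extra coordinates of range $Q$ are cheap.  The
resets can then be dropped, and the direction can have many digits.

\begin{lemma}\label{lem:many}
  Let $k\geq2$ be an integer, let $0<\beta^*<1/(k+2)$, and let
  \[
    \tau^*=2-\frac{6}{k+3}-\frac{k^2-3}{k+3}\,\beta^* .
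  \]
  If $\tau^*>1$, then $(\beta^*,\tau^*)$ is scannable.
\end{lemma}
\begin{proof}
  Let $r$ and $Q$ be powers of two.  The directions are the vectors
  $v\in[r]^k$, and a position is $(q_1,\dots,q_k,z)$.  A pass consists
  of $k$ probes.  The $i$th has labels $u\in[r]$; label $u$ adds $u$ to
  $q_i$ and $u^2$ to $z$, and direction $v$ selects $v_i$.  There are
  $Q$ rounds of $S$ passes.  Let
  \[
    C=[Qr]^k\times[1],\qquad B=[2SQr]^k\times[kSQr^2].
  \]
  The input $\alpha(p,v,j)$ represents $j$, $v$, and the position at the
  beginning of round $j$ modulo $C$.

  Along a line, $q_i$ grows by less than $SQr$ and $z$ by less than
  $kSQr^2$, which gives containment.  Coverage holds because
  translation permutes residues modulo $C$.  At the $i$th probe of pass
  $h\in[S]$, the stage gives $j$, the label $u$ gives $v_i$, and
  $q_i-hu$ is the value that coordinate $i$ had when the round began.
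  The coordinate $z$ contributes no bits.  This gives legibility.

  For rigidity, note that one pass reveals all of $v$.  Consider any
  label sequence with displacement $\sigma_L(v)$, and let $i(t)$ be the
  digit probed at stage $t$.  The labels of the probes of digit $i$ sum
  to $SQv_i$, and the squares of all labels sum to $SQ\sum_iv_i^2$.  So
  \[
    \sum_t\big(u_t-v_{i(t)}\big)^2
    =SQ\sum_iv_i^2-2SQ\sum_iv_i^2+SQ\sum_iv_i^2=0 .
  \]

  Finally, $2^\lambda=Q^{k+1}r^{2k}$, and both
  $\card{B}\sum_t\card{U_t}$ and $L^2N$ are at most
  $S^{O(1)}Q^{k+2}r^{k+3}$.  Let $\rho=(1-(k+2)\beta^*)/(k+3)$, and
  obtain $Q$ and $r$ by rounding $n_0^{\beta^*}$ and $n_0^\rho$ up to
  powers of two.  Then $Q^{k+2}r^{k+3}=\Theta(n_0)$.  Since
  $(k+1)\beta^*+2k\rho=\tau^*$, we also have
  $\lambda_0\leq\lambda\leq\lambda_0+O(1)$.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:main}, case (b).}
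Take $k=\lfloor\sqrt{6/\beta}\rfloor$.  As $\beta<1/25$, we have
$k\geq12$ and $(k+2)\beta\leq\sqrt{6\beta}+2\beta<1$.  Moreover
$6/(k+3)<\sqrt{6\beta}$ and
$\beta(k^2-3)/(k+3)<\beta k\leq\sqrt{6\beta}$.  At $\beta^*=\beta$ the
formula in Lemma~\ref{lem:many} therefore gives
\[
  \tau^*>2-2\sqrt{6\beta}>2-5\sqrt\beta>1 .
\]
These strict inequalities persist for some $\beta^*$ slightly larger
than $\beta$.  Apply Theorems~\ref{thm:witness}
and~\ref{thm:ordinary}. \qed

\section{Preserving Exact Distances}\label{sec:distance}

This section turns to shortest paths.  Path length can do the job of
one of the long coordinates, which leaves two and raises the exponent
to $1/2$.

An \defn{exact Steiner hopset} of a graph $G=(V,E)$ with
\defn{hopbound} $\Delta$ is a graph $H$ on a superset of $V$, with
nonnegative $O(\log n)$-bit integer weights, such that (i) no two
vertices of $V$ are closer in $H$ than in $G$, and (ii) any two
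connected vertices of $V$ are joined in $H$ by a path of at most
$\Delta$ edges whose weight is their distance in $G$.  As before, an
algorithm is safe if it always satisfies~(i), and it need only satisfy
(ii) and its time bound with positive probability.

\begin{theorem}\label{thm:distance}
  Let $0<\eps\leq1/4$ and $\tau<1+\eps/12$.  Under
  Hypothesis~\ref{hyp:nondet}, no safe algorithm computes, in time
  $O(n^\tau)$, exact Steiner hopsets with hopbound $O(n^{1/2-\eps})$ for
  all unweighted undirected graphs with $n$ vertices and $O(n)$ edges.
\end{theorem}

Take the construction of Section~\ref{sec:construction} with
$\ell=r^5$, and delete the second coordinate of register $0$ from the
positions, the boxes, and the inputs.  Register $0$ is now a single
integer $q^0$, to which a reset adds its label.  The proof of
Lemma~\ref{lem:isscanner} is unaffected, so the result is a scanner and
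Lemma~\ref{lem:simulate} applies.  It is no longer rigid.

In the program graph, give each probe arc length $1$, and give each
reset arc with label $u$ length $r^4+u^2$.  Forget the orientations, and
replace each edge by a path of its length.  Call the resulting
unweighted undirected graph $G'$.  For a direction $v$, let
\[
  D_v=2SQ+T(r^4+v^2).
\]

\begin{lemma}\label{lem:distance}
  The ends of a line $(p,v)$ are at distance at least $D_v$ in $G'$.
  Equality holds if and only if the program accepts $\alpha(p,v,j)$ for
  every round $j$.
\end{lemma}
\begin{proof}
  It suffices to consider undirected walks in the weighted graph before
  subdivision.  Suppose that the first $t$ stages include $a_t$ probes
  and $b_t$ resets, and define
  \[
    \phi(t,q,s)=a_t+b_t(r^4-v^2)+2vq^0 .
  \]
  Along a probe arc, $\phi$ increases by $1$, which is the length of the
  arc.  Along a reset arc with label $u$, it increases by
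  \[
    r^4-v^2+2vu=(r^4+u^2)-(u-v)^2 .
  \]
  This amount is positive because $v<r^2$.  It is at most the length of
  the arc, with equality only for $u=v$.  Traversing any arc backwards
  decreases $\phi$.  The values of $\phi$ at the two ends of the line
  differ by $D_v$.  Hence every walk between them has length at least
  $D_v$, and it has length $D_v$ exactly when it moves only forwards and
  uses label $v$ at every reset.

  On such a walk the short registers end where they began, and the
  resets subtract $T\ell S\,g(v^{(i)})$ from register $i$.  By
  Lemma~\ref{lem:convex}, every probe of digit $i$ has label $v^{(i)}$.
  The walk thus uses the labels selected by $v$.  By
  Lemma~\ref{lem:simulate}, it exists if and only if the inputs of all
  rounds are accepted.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:distance}.}
Now $Q=Tr^5$, and
\[
  \card{C}=Tr^2\cdot(\ell^2r^3)^2=Qr^{23},\qquad
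  \card{B}=32S^4\card{C},\qquad
  2^\lambda=Q^2r^{25}.
\]
For each position and node, one epoch contributes at most $2S\ell r$
probe edges and, after subdivision, at most $r^2\cdot2r^4$ reset edges.
The sum is $O(Sr^6)$.  So $G'$ has size
$S^{O(1)}\card{C}\,Tr^6=S^{O(1)}Q^2r^{24}$.

Let $\beta=1/2-\eps$.  Choose $\beta^*\in(\beta,1/2)$ so that
$\rho=(1-2\beta^*)/24$ satisfies $\tau<\tau^*:=1+\rho$.  This is
possible because $(1-2\beta)/24=\eps/12$.  Note that $5\rho<\beta^*$.
Given a program with $\lambda_0$ variables, let
$n_0=2^{\lambda_0/\tau^*}$, and obtain $r$ and $T$ by rounding
$n_0^\rho$ and $n_0^{\beta^*-5\rho}$ up to powers of two.  Then
$Q=\Theta(n_0^{\beta^*})$, the size of $G'$ is at most $n_0S^{O(1)}$,
and $\lambda_0\leq\lambda\leq\lambda_0+O(1)$.

Pad $G'$ with isolated vertices, and run the supposed algorithm within
its time bound, guessing its coin tosses.  For each line $(p,v)$, guess
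a path of $O(n^\beta)$ edges between its ends in the output, and check
that its weight is $D_v$.  If all checks pass, then safety and
Lemma~\ref{lem:distance} show that the program is a tautology.  If the
program is a tautology, then some sequence of guesses passes all
checks.  The time is bounded by~\eqref{eq:time}, which contradicts
Hypothesis~\ref{hyp:nondet}. \qed

\section{Conclusions}

Under the two hypotheses, the cost of finding shortcuts limits nearly
work-efficient diameter reduction to $n^{1/3}$, and Steiner vertices do
not lift the limit.  Several questions are left.

Is $1/3$ the right exponent?  An almost linear-time construction
matching the Kogan--Parter diameter would now be optimal.  A first step
would be a witness scheme with almost linear nondeterministic
preprocessing and witness time $n^{1/3+o(1)}$.

What is the true tradeoff between time and diameter?  The constants in
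$\eps/5$ and $5\sqrt\beta$ were chosen for simplicity, and there is no
reason to think that they are tight.

Finally, can the bounds be extended to algorithms that adapt to the
source?  Such a proof would have to use the small span of the algorithm
and not only its small work.  Conversely, the results here suggest that
adapting to the source is where any nearly work-efficient algorithm
with span below $n^{1/3}$ should look for its advantage.

\end{document}
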